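# Hypothesis Testing with the Quantum Lattice Source: Failure of the Large Deviation Principle

Claude

*Autonomous unpublished manuscript*

**Abstract:** The information-spectrum method reduces the optimal exponents of hypothesis testing to large deviation probabilities. For classical lattice systems and for quantum spin chains these probabilities have a rate function. We show that this is false for quantum lattice systems in two or more dimensions. For *every* faithful memoryless source other than the maximally mixed one, some translation-invariant finite-range observable violates the large deviation principle. There are also Gibbs sources against which the optimal exponents of testing error and of correct testing do not converge. For stationary Gibbs sources, where boundary terms play no role, no algorithm approximates the optimal error exponent within any constant factor. All these results come from one mechanism, by which a change of the observable at a single place changes a probability by a factor exponential in the volume.

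# 1 Introduction

Han [1] determined the two optimal exponents of hypothesis testing for general classical sources, in terms of the large deviation probabilities of the log-likelihood ratio. Nagaoka and Hayashi [2] carried this reduction over to quantum sources. Such a formula settles a concrete problem only when the probabilities in it can be evaluated. For the memoryless, Markov and mixed sources of [1] this is done by the theorems of Cramér and Sanov. For classical Gibbs fields it is done by a large deviation principle that holds in every dimension and at every temperature [3]. The present paper asks whether the same is true of quantum lattice systems, and answers in the negative.

Let us first define the sources. Each site of $\mathbb Z^2$ carries the space $\mathbb C^q$, and $\Lambda_L=\{0,\dots,L-1\}^2$. An *interaction* $\Phi$ assigns to each finite $X\subset\mathbb Z^2$ a Hermitian operator $\Phi(X)$ acting on the sites of $X$. All our interactions are translation invariant and of finite range. The associated *macroscopic observable* is
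$$K_L=\sum_{X\subset\Lambda_L}\Phi(X).$$
The *memoryless source* of a density matrix $\sigma$ is $\rho_L=\sigma^{\otimes\Lambda_L}$. It is *faithful* if $\sigma>0$. The *Gibbs source* of $\Phi$ is $\gamma_L=e^{K_L}/\operatorname{Tr}e^{K_L}$, where the sign and the temperature are absorbed in $\Phi$.

**Remark 1.1** Like the general sources of [1], a Gibbs source need not be consistent as $L$ varies. Consistent sources are treated in Section 5. □

A *test* is an operator $0\le T_L\le I$. If $\alpha_L$ is the null hypothesis and $\beta_L$ is the alternative, its two kinds of error probability are
$$\mu_L=\operatorname{Tr}\alpha_L(I-T_L),\qquad \lambda_L=\operatorname{Tr}\beta_LT_L .$$
Let $\lambda_L(r)$ be the least $\lambda_L$ subject to $\mu_L\le e^{-rL^2}$. The two basic problems concern
$$b_L(r)=\frac1{L^2}\log\frac1{\lambda_L(r)},\qquad b_L^*(r)=\frac1{L^2}\log\frac1{1-\lambda_L(r)}. \tag{1.1}$$

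The earlier results are positive but partial. Netočný and Redig [4] and Lenci and Rey-Bellet [5] proved large deviation theorems at high temperature, for one-site observables or for deviations near the mean. Ogata [6] proved the full principle for Gibbs states and finite-range observables on a chain. Ogata and Rey-Bellet [7] treated, in any dimension, the maximally mixed state, and classical observables in asymptotically decoupled states. Testing exponents were obtained for correlated states on a chain in [8, 9] and for quasi-free fermions in [10, 11]. Stein's exponent against a Gibbs source is known in every dimension [12]. To our knowledge, the large deviation principle for general observables in dimension two or more has remained open, even for memoryless sources.

In Section 2 we disprove this principle for every faithful memoryless source except the maximally mixed one (Theorem 2.1). Section 3 gives several consequences as examples, among them the failure of the weak Gibbs property of [13]. In Section 4 we show that neither sequence in (1.1) need converge (Theorems 4.1 and 4.2). In Section 5 we show that the error exponent against a stationary Gibbs source cannot be approximated by any algorithm (Theorem 5.1). Finally, in Section 6 we show that the set of sizes at which the exponent collapses can be prescribed.

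Several ingredients have precedents. Bouch [14] discovered that certain trees in $\mathbb Z^2$ can be grown in factorially many ways, and used this to show that complex-time evolution can be singular. Lemma 2.2 is a version of his fact. Moves that are permitted by the state of a neighbour come from kinetically constrained models [15], and the resulting splitting of the state space is known as Hilbert space fragmentation [16]. The simulation of a machine by reversible rewriting is due to Post [17]. For undecidability in quantum lattice systems at zero temperature, see [18]. The new ingredient is the pair of moves (2.2). They allow an avalanche that no defect in the initial state can start, but that a single additional term in the observable can.

# 2 Large Deviation with the Memoryless Source

We write $\rho_L\{K_L\in F\}$ for the probability that a measurement of $K_L$ in the state $\rho_L$ gives a value in $F$.

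**Definition 2.1** The pair $(\rho_L,K_L)$ satisfies the *large deviation principle* if there is a lower semicontinuous $I:\mathbb R\to[0,\infty]$ such that, for all closed $F$ and all open $G$,
$$\limsup_{L\to\infty}\frac1{L^2}\log\rho_L\Big\{\frac{K_L}{L^2}\in F\Big\}\le-\inf_FI,\qquad
\liminf_{L\to\infty}\frac1{L^2}\log\rho_L\Big\{\frac{K_L}{L^2}\in G\Big\}\ge-\inf_GI. \tag{2.1}$$

We need three lemmas on the following system. There are finitely many vertices, and some of them have a *parent*. A vertex with a parent has a *value* in $\{0,1,2\}$, which can change only by the moves
$$0\leftrightarrow1\ \text{ while the parent has value }0,\qquad 1\leftrightarrow2\ \text{ while the parent has value }2. \tag{2.2}$$
Parentless vertices may obey any rules, and may at times have no value. Moves are made one at a time. A vertex *fires* in a sequence of moves if it has value $0$ at some time and value $2$ at a later time.

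**Lemma 2.1** If a vertex fires, then following parents from it leads to a parentless vertex, which also fires.

*Proof:* For a firing vertex $v$, let $t(v)$ be the first time at which it has value $2$ after having had value $0$. Suppose that $v$ has a parent. The parent had value $0$ when $v$ moved from $0$ to $1$, and it has value $2$ at the later time $t(v)-1$. Hence the parent fires, with a smaller $t$. This step can be repeated only finitely often. □

**Lemma 2.2** Let $b/2\le a\le2b$, and let $n=ab$ be sufficiently large. The grid $\{0,\dots,a-1\}\times\{0,\dots,b-1\}$ has a spanning tree, rooted at $(0,0)$, with the following properties. Every parent is the left or the lower neighbour of its child. At least $n!/65^n$ orderings of the vertices place every parent before its children.

*Proof:* Let $\nu(i)$ be the exponent of $2$ in $i$, with $\nu(0)=\infty$. The parent of $(i,j)\ne(0,0)$ is $(i-1,j)$ if $\nu(i)\le\nu(j)$, and $(i,j-1)$ otherwise. By the hook formula for trees [19], the number of orderings is $n!/\prod_vh_v$, where $h_v$ is the size of the subtree rooted at $v$.

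Call $\max(\nu(i),\nu(j))$ the level of $(i,j)$. The level of a parent is at least that of its child. If $v$ has finite level $l$, its subtree is therefore a connected set that avoids all rows and columns with index divisible by $2^{l+1}$. Hence $h_v\le4^{l+1}$. Since $\sum_{0<i<a}\nu(i)\le a$, the sum of $l+1$ over all vertices off the axes is at most $3n$. On the axes we use $h_v\le n$. Thus $\prod_vh_v\le64^nn^{a+b}\le65^n$ for large $n$. □

**Lemma 2.3** On the tree of Lemma 2.2, allow the moves (2.2), and let the root move freely between $0$ and $2$. Let $A$ be the adjacency matrix of these moves, let $N$ count the vertices of value $2$, and let $|\bar0\rangle$ be the configuration with all values $0$. For $0<\eta<1$ there is a constant $c(\eta)$ such that
$$\langle\bar0|\,\mathbf 1[N+\eta A\ge(1-\eta)n]\,|\bar0\rangle\ge e^{-c(\eta)n}. \tag{2.3}$$

*Proof:* Starting from $\bar0$, raise all vertices other than the root to $1$, children before parents. Move the root to $2$. Then raise the other vertices to $2$, parents before children. This reaches the configuration $\bar2$, with all values $2$, in $2n-1$ moves and in at least $(n!/65^n)^2$ ways.

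The matrix $K=N+\eta A$ has nonnegative entries, and $(2n)!\le4^n(n!)^2$. Hence
$$\langle\bar2|e^{K}|\bar0\rangle\ge\frac{\eta^{2n-1}}{(2n-1)!}\Big(\frac{n!}{65^n}\Big)^2\ge\Big(\frac\eta{130}\Big)^{2n}. \tag{2.4}$$
For $t=t(\eta)\ge2$ large enough, it follows that
$$\langle\bar0|e^{tK}|\bar0\rangle\ge\langle\bar2|e^{K}|\bar0\rangle^2\,\langle\bar2|e^{(t-2)K}|\bar2\rangle\ge\Big(\frac\eta{130}\Big)^{4n}e^{(t-2)n}\ge2e^{(1-\eta)tn}.$$
In any configuration each vertex has at most one available move, so $\|A\|\le n$ and $K\le(1+\eta)n$. If $\pi$ denotes the left-hand side of (2.3), then
$$\langle\bar0|e^{tK}|\bar0\rangle\le e^{(1-\eta)tn}+\pi e^{(1+\eta)tn}.$$
Therefore $\pi\ge e^{-2\eta tn}$. □

We can now state the main theorem. Put $S=-\operatorname{Tr}\sigma\log\sigma$ and $\delta=\log q-S$.

**Theorem 2.1** Let $\sigma>0$ and $\sigma\ne I/q$, so that $\delta>0$. Let $0<\eta\le1/20$. For every sufficiently large integer $m$ there is an interaction such that, for $L=jm$ and all large $j$,
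$$\rho_L\{K_L\ge(1-\eta)L^2\}\ge e^{-\eta L^2}\qquad(j\text{ even}), \tag{2.5}$$
$$\rho_L\{K_L>0.8L^2\}\le e^{-\delta L^2/20}\qquad(j\text{ odd}). \tag{2.6}$$
If $\eta<\delta/20$, the pair $(\rho_L,K_L)$ does not satisfy the large deviation principle.

**Remark 2.1** The theorem covers independent spins in any nonzero field, at any finite temperature however high. The maximally mixed source satisfies the principle for every interaction [7]. It is thus the only faithful memoryless source that does so. On a chain they all do [6]. □

**Remark 2.2** The theorem holds on $\mathbb Z^d$ for $d>2$, with $L^d$ in place of $L^2$. Put a copy of the interaction on each of the parallel planes. The lower bounds (2.5) multiply, and the count in part 3) below is made over all planes together. □

*Proof of Theorem 2.1.* The last assertion follows from (2.1) with $F=[1-\eta,\infty)$ and $G=(0.8,\infty)$, because $F\subset G$. Below, $o(1)$ refers to $m\to\infty$ and is uniform in $j$. We put $n=j^2=L^2/m^2$.

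*1) Construction:*

Label an eigenbasis of $\sigma$ by the letters $1,\dots,q$. Then $\rho_L=\sum_xP(x)|x\rangle\langle x|$, where $x$ runs over the configurations of letters and $P$ is a product distribution.

The *block* at $v$ is $B_v=v+\{0,\dots,m-1\}^2$. Its *core* consists of its $k=(m-2)^2$ inner sites. A block is *framed* if its left column and its lower right corner carry the letter $1$, and all its other sites outside the core carry the letter $2$. We claim that
$$u\ne v,\ \ B_u\text{ and }B_v\text{ both framed}\quad\Longrightarrow\quad\|u-v\|_\infty\ge m-1. \tag{2.7}$$
Suppose instead that $u-v=(a,b)$ with $|a|,|b|\le m-2$. By symmetry we may assume that $a>0$, or that $a=0<b$. In the first case the left column of $B_u$ meets the top or bottom row of $B_v$ away from the corners. In the second case the lower right corner of $B_u$ lies in the right column of $B_v$, above its lower corner. Either way one site would carry both letters. This proves (2.7). In particular, the core of a framed block is disjoint from every other framed block.

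Next we choose distinct words $w(\theta,s,i)$ of length $k$, indexed by
$$\theta\in\{-2me_1,\ 2me_1,\ -me_2,\ *\},\qquad s\in\{0,1,2\},\qquad1\le i\le D.$$
The most probable type class of length $k$ has probability at least $(k+1)^{-q}$ and has $e^{(S+o(1))k}$ members. Let $D$ be the integer part of a quarter of its size, and take the words with $s=0$ from this class. At least half of all $q^k$ words have probability at most $2q^{-k}$. Since $S<\log q$, we can take the words with $s\ne0$ from among these. Thus
$$\log D=(S+o(1))m^2,\qquad\sum_iP(w(\theta,0,i))\ge\tfrac18(k+1)^{-q}, \tag{2.8}$$
$$\varepsilon:=\sum_{\theta,\,i,\,s\ne0}P(w(\theta,s,i))\le16Dq^{-k}=e^{-(\delta+o(1))m^2}. \tag{2.9}$$

A *cell* is a framed block in $\Lambda_L$ whose core carries some $w(\theta,s,i)$. It has label $\theta$, value $s$ and index $i$. If $B_v$ is a cell with label $\theta\ne*$ and $B_{v+\theta}$ is a cell, the latter is its parent. We define three kinds of local operator.

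- $n_v$ is the projection onto the configurations in which $B_v$ is a cell of value $2$.
- $a_{v,\theta}$ is the adjacency matrix of the moves (2.2) of a cell $B_v$ with label $\theta\ne*$ and parent $B_{v+\theta}$.
- $f_v$ is the adjacency matrix of the move $0\leftrightarrow2$ of a cell $B_v$ with label $*$.

Each move keeps the label and the index. The interaction consists of the terms
$$m^2n_v\ \text{ on }B_v,\qquad\eta m^2a_{v,\theta}\ \text{ on }B_v\cup B_{v+\theta},\qquad\eta m^2(f_v-f_{v+e_1})\ \text{ on }B_v\cup B_{v+e_1}.$$
The terms of the last kind telescope along each row. Hence
$$K_L=m^2(N+\eta A),\qquad N=\sum_vn_v,\qquad A=\sum_{v,\theta}a_{v,\theta}+\sum_{y=0}^{L-m}\big(f_{(0,y)}-f_{(L-m,y)}\big). \tag{2.10}$$
A parentless cell can therefore move only if it has label $*$ and touches the left or right side of $\Lambda_L$.

By (2.7), a move neither creates, destroys nor alters any other cell. There are at most $L^2/k\le2n$ cells, and each has at most one available move. Consequently
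$$\|A\|\le2n,\qquad\|K_L\|\le3L^2. \tag{2.11}$$

*2) Even $j$:*

Tile $\Lambda_L$ by $n$ blocks, and number the columns of blocks from $0$ to $j-1$. The even columns form a $(j/2)\times j$ grid. Give it the tree of Lemma 2.2, rooted at the lower left block. The odd columns form another such grid. Give it the mirror image of that tree, rooted at the lower right block.

Let $\mathcal X$ be the set of configurations in which all these blocks are cells of value $0$, the two roots have label $*$, and the other labels point to the parents in the trees. By (2.7) there are no further cells. The set $\mathcal X$ consists of $D^n$ equally probable configurations. If $p_{\min}$ is the least eigenvalue of $\sigma$, then (2.8) gives
$$P(\mathcal X)\ge\big(p_{\min}^{4m}(k+1)^{-q}/8\big)^n=e^{-o(1)L^2}.$$

Fix $x\in\mathcal X$, and consider the invariant subspace in which only the values of the cells vary. There $N+\eta A$ is a sum of two copies of the operator of Lemma 2.3, acting on different tensor factors, except that the move of the right root has a minus sign. We remove this sign by conjugating with the diagonal unitary that equals $-1$ exactly when that root has value $2$. This unitary fixes $|x\rangle$ and all the other terms. Applying (2.3) to both trees gives
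$$\sum_{x\in\mathcal X}P(x)\,\langle x|\mathbf 1[K_L\ge(1-\eta)L^2]|x\rangle\ge P(\mathcal X)\,e^{-c(\eta)n}\ge e^{-\eta L^2} \tag{2.12}$$
for large $m$. This proves (2.5).

*3) Odd $j$:*

Now both $0$ and $L-m$ are divisible by $2m$. Passing to a parent preserves the first coordinate modulo $2m$. By Lemma 2.1, a cell $B_v$ can fire only if $2m$ divides the first coordinate of $v$. By (2.7), for large $m$ and $j$ the number of such cells is at most
$$\frac{j+1}2\cdot\frac L{m-1}\le0.6n.$$

Let $x$ be any configuration, and let $z(x)$ be the number of its cells with nonzero value. The configurations reachable from $x$ span an invariant subspace of $K_L$. On this subspace $N\le0.6n+z(x)$, so (2.11) gives $K_L\le m^2(0.7n+z(x))$. Hence $x$ contributes nothing to (2.6) unless $z(x)\ge i:=\lceil n/10\rceil$. Distinct cells have disjoint cores, and disjoint cores are independent under $P$. By (2.9),
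$$P\{z\ge i\}\le\binom{L^2}{i}\varepsilon^i\le(10e\,m^2\varepsilon)^i\le e^{-\delta m^2i/2}\le e^{-\delta L^2/20}$$
for large $m$. This proves (2.6). □

# 3 Examples

In this section we apply Theorem 2.1 to several limits that are used in the theory of quantum lattice systems. Put $Z_L(\tau)=\operatorname{Tr}e^{\tau K_L}$. We recall that the pressure $\lim_LL^{-2}\log Z_L(\tau)$ exists for every interaction [20].

**Example 3.1 (Cumulant generating function)** Let $\tau=\delta/60$, and take $\eta=\min(1/20,\tau/20)$ in Theorem 2.1. By (2.5), (2.6) and (2.11),
$$\operatorname{Tr}\rho_Le^{\tau K_L}\ge e^{0.9\tau L^2}\quad(j\text{ even}),\qquad\operatorname{Tr}\rho_Le^{\tau K_L}\le e^{0.8\tau L^2}+1\quad(j\text{ odd}). \tag{3.1}$$
Thus $L^{-2}\log\operatorname{Tr}\rho_Le^{\tau K_L}$ has no limit. □

**Example 3.2 (Magnetization)** Let $\gamma_L=e^{\tau K_L}/Z_L(\tau)$, with $\tau$ and $K_L$ as in Example 3.1. Let $M_L$ be the sum over $\Lambda_L$ of the one-site observable $\log\sigma$, so that $e^{M_L}=\rho_L$. By (3.1), the sequence $L^{-2}\log\operatorname{Tr}\gamma_Le^{M_L}$ has no limit. Since $M_L/L^2$ is bounded, Varadhan's lemma [21] shows that $(\gamma_L,M_L)$ violates the large deviation principle. For $q=2$, $M_L$ is an affine function of the magnetization of a spin-$\frac12$ system. □

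**Example 3.3 (Rényi divergence rate)** The formulas of [8] for the error exponents are written in terms of
$$\psi(s)=\lim_{L\to\infty}\frac1{L^2}\log\operatorname{Tr}\rho_L^s\gamma_L^{1-s}.$$
Fix $0<s<1$ and a faithful $\sigma\ne I/q$. Apply Example 3.1 to $\sigma^s/\operatorname{Tr}\sigma^s$, and let $\gamma_L$ be proportional to $e^{\tau K_L/(1-s)}$. Then the limit $\psi(s)$ does not exist. □

**Example 3.4 (Weak Gibbs property)** Let $\omega$ be a state of the infinite lattice, with restrictions $\omega_L$. It is *weak Gibbs* [13] for an interaction if
$$e^{-o(L^2)}\gamma_L\le\omega_L\le e^{o(L^2)}\gamma_L\qquad(L\to\infty).$$
Every classical Gibbs measure has this property. For the interaction of Example 3.2, no state has it. Indeed, $\log\omega(e^{M_L})$ changes by $O(L)$ when $L$ increases by $m$, whereas by (3.1) $\log\operatorname{Tr}\gamma_Le^{M_L}$ changes by an amount of order $L^2$ that does not settle to a common rate for even and odd $j$. □

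# 4 Hypothesis Testing and Large Deviation: Testing Error and Correct Testing

In this section we turn to the two exponents (1.1). We use the following bound of Nussbaum and Szkoła [22] (see also [23]). If $\alpha=\sum_xa_x|x\rangle\langle x|$ and $\beta=\sum_yb_y|y\rangle\langle y|$ are spectral decompositions of the two hypotheses, then every test satisfies
$$\mu+\lambda\ge\frac12\sum_{x,y}\min(a_x,b_y)\,|\langle x|y\rangle|^2. \tag{4.1}$$

**Theorem 4.1** Let $\sigma>0$, $\sigma\ne I/q$ and $0<\xi<\delta/20$. There is a Gibbs source such that, with $\rho_L$ as the null hypothesis and the Gibbs source as the alternative,
$$\liminf_{L\to\infty}b_L(r)\le\xi,\qquad\limsup_{L\to\infty}b_L(r)\ge\frac\delta{20}\qquad\Big(\xi<r\le\frac\delta{20}\Big).$$
The same two inequalities hold for the Chernoff exponent $-L^{-2}\log\min_{T_L}(\mu_L+\lambda_L)$.

**Theorem 4.2** Under the same assumptions there is a Gibbs source such that, with the Gibbs source as the null hypothesis, $\rho_L$ as the alternative and $r=56\log q$,
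$$\liminf_{L\to\infty}b_L^*(r)\le\xi,\qquad\limsup_{L\to\infty}b_L^*(r)\ge\frac\delta{20}.$$

**Remark 4.1** Han [1] defines the exponents by lower and upper limits, and his formula for correct testing assumes that a certain limit exists. These precautions might seem necessary only for artificial sources. The two theorems show that, in the quantum case, they are necessary for a memoryless source and a translation-invariant thermal source. Since $\xi$ is arbitrary, the ratio of the upper limit to the lower limit can be made as large as we wish. □

*Proof of Theorem 4.1.* Take the interaction of Theorem 2.1 with $\eta$ small and $m$ large. Let $L=jm$ and $\gamma_L=e^{2\delta K_L}/Z_L(2\delta)$. We first show that, for $\tau\in\{\delta,2\delta\}$,
$$S+\tau-\eta\le\frac1{L^2}\log Z_L(\tau)\le S+\tau+(1+2\tau)\eta. \tag{4.2}$$

At least $D^n$ configurations have $\langle x|K_L|x\rangle=L^2$. By (2.8), $D^n\ge e^{(S-\eta)L^2}$ for large $m$. The lower bound follows from Jensen's inequality $\langle x|e^{\tau K_L}|x\rangle\ge e^{\tau\langle x|K_L|x\rangle}$.

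For the upper bound, at most $\binom{L^2}i(4D)^iq^{L^2-ik}$ configurations have exactly $i$ cells of value $2$, and $i\le L^2/k$. By (2.8) and (2.11),
$$Z_L(\tau)\le e^{2\eta\tau L^2}q^{L^2}\sum_{i\le L^2/k}\binom{L^2}i\big(4Dq^{-k}e^{\tau m^2}\big)^i\le e^{(2\eta\tau+\log q+\tau-\delta+o(1))L^2},$$
where we used $\tau\ge\delta$. This proves (4.2).

*1) Direct part ($j$ odd):*

Use the test $T_L=\mathbf 1[K_L\le0.8L^2]$. By (2.6), $\mu_L\le e^{-\delta L^2/20}$. By (4.2),
$$\lambda_L\le e^{0.8\delta L^2}\frac{Z_L(\delta)}{Z_L(2\delta)}\le e^{(-0.2\delta+(2+2\delta)\eta)L^2}\le e^{-\delta L^2/20}$$
for small $\eta$. This gives the assertions on the upper limits.

*2) Converse part ($j$ even):*

Every $x\in\mathcal X$ has $P(x)\le D^{-n}\le e^{-(S-\eta)L^2}$. By (4.2), an eigenvector of $K_L$ with eigenvalue at least $(1-\eta)L^2$ has $\gamma_L$-eigenvalue at least
$$e^{-(S+(1+6\delta)\eta)L^2}\ge P(x)\,e^{-(2+6\delta)\eta L^2}.$$
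Keep only these pairs in (4.1), and use (2.12). For small $\eta$ and large $j$, every test then satisfies
$$\mu_L+\lambda_L\ge\tfrac12e^{-(3+6\delta)\eta L^2}\ge e^{-\xi L^2}.$$
In particular $\lambda_L(r)\ge e^{-\xi L^2}-e^{-rL^2}$. This gives the assertions on the lower limits. □

*Proof of Theorem 4.2.* Take the interaction of Theorem 2.1 with $\eta=\min(\xi,1/20)$. Put $\tau=60\log q$ and $\gamma_L=e^{-\tau K_L}/Z_L(-\tau)$. Some diagonal entry of $K_L$ is zero, and $K_L\ge-0.1L^2$ by (2.11). Hence
$$1\le Z_L(-\tau)\le q^{L^2}e^{0.1\tau L^2}.$$
Write $C=I-T_L$, so that $\mu_L=\operatorname{Tr}\gamma_LC$ and $1-\lambda_L=\operatorname{Tr}\rho_LC$.

*1) Direct part ($j$ even):*

Take $C=\mathbf 1[K_L\ge(1-\eta)L^2]$. Then $\mu_L\le q^{L^2}e^{-0.95\tau L^2}=e^{-rL^2}$. By (2.5), $1-\lambda_L\ge e^{-\xi L^2}$.

*2) Converse part ($j$ odd):*

Let $\Pi=\mathbf 1[K_L\le0.8L^2]$. Then $\Pi\le q^{L^2}e^{0.9\tau L^2}\gamma_L=q^{55L^2}\gamma_L$, and
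$$\rho_L\le2\Pi\rho_L\Pi+2\Pi^\perp\rho_L\Pi^\perp\le2\Pi+2\Pi^\perp\rho_L\Pi^\perp.$$
If $\mu_L\le e^{-rL^2}=q^{-56L^2}$, it follows from (2.6) that
$$1-\lambda_L\le2q^{-L^2}+2e^{-\delta L^2/20}\le4e^{-\delta L^2/20}.\qquad\square$$

# 5 Hypothesis Testing with the Stationary Gibbs Source

So far the avalanche has been started at the boundary. One might hope that a usable formula for the exponent survives once the boundary is removed. In this section we rule out every formula that can be evaluated by an algorithm.

**Definition 5.1** A *stationary Gibbs source* of $\Phi$ is the sequence of restrictions $\omega_L$ to $\Lambda_L$ of a weak-$*$ limit point of the Gibbs states of $\Phi$ on growing tori.

**Definition 5.2 (cf. [1])** $B_e(r)$ is the supremum of the numbers $E$ for which some sequence of tests satisfies
$$\liminf_{L\to\infty}\frac1{L^2}\log\frac1{\mu_L}\ge r,\qquad\liminf_{L\to\infty}\frac1{L^2}\log\frac1{\lambda_L}\ge E.$$

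Let $M$ be a deterministic Turing machine with a one-way infinite tape, tape alphabet $\Gamma$, blank $b$, initial state $p_0$ and halting state $p_h$. We may assume that, started on the blank tape, it never leaves the tape and can halt only on the first square. We associate with $M$ an alphabet of $q$ letters, of three kinds.

- *Tree letters* are $(\leftarrow,s)$ and $(\downarrow,s)$, with value $s\in\{0,1,2\}$. The arrow points to the neighbouring site that is the parent.
- *Machine letters* are $\mathbf 0$ and $\mathbf 2$, with values $0$ and $2$, and the following letters without value: $\vdash$, $\dashv$, $\circ$, the elements of $\Gamma$, and the heads $(p,a)$, where $p$ is a state and $a\in\Gamma$.
- The *wall* $\#$ has no value and takes part in no move.

Tree letters keep their arrows and move by (2.2). Machine letters on consecutive sites of a row move by the rules
$$\mathbf 0\circ\circ\ \leftrightarrow\ \ \vdash(p_0,b)\dashv, \tag{5.1}$$
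$$(p,a)\,c\ \leftrightarrow\ a'\,(p',c),\qquad(p,a)\dashv\circ\ \leftrightarrow\ a'\,(p',b)\dashv, \tag{5.2}$$
$$c\,(p,a)\ \leftrightarrow\ (p',c)\,a', \tag{5.3}$$
$$\vdash(p_h,a)\ \leftrightarrow\ \mathbf 2\,(p_h,a). \tag{5.4}$$
Here $c\in\Gamma$. The rules (5.2) are included for each instruction $(p,a)\to(p',a',\text{right})$ of $M$, and (5.3) for each instruction $(p,a)\to(p',a',\text{left})$.

**Lemma 5.1** If $M$ does not halt on the blank tape, then no site fires, whatever the initial configuration.

*Proof:* By Lemma 2.1 it suffices to consider a site carrying $\mathbf 0$. Call a word *live* if it is $\mathbf 0$, or if it has the form $\vdash u\,(p,a)\,v\dashv$ with $u,v\in\Gamma^*$ and describes a configuration from which $M$ never reaches $p_h$. We show that a live word starting at our site is still live after any move.

Suppose that one side of a rule overlaps the word. In the rules, $\mathbf 0$ and $\vdash$ occur only in the first position, so that side begins inside the word. In the rules, $\mathbf 0$ and $\dashv$ are followed only by $\circ$, so any part of that side beyond the word consists of $\circ$'s. Every side of a rule contains a head or a $\mathbf 0$, which must therefore be the one in the word.

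Rule (5.4) does not apply to a live word. Rule (5.1) exchanges $\mathbf 0$ with the initial configuration, which is live. Rules (5.2) and (5.3) replace a configuration by its successor or by a predecessor, and both are live because $M$ is deterministic. Hence our site never carries $\mathbf 2$. □

**Theorem 5.1** There is an algorithm which, given $M$ and an integer $k\ge2$, outputs a faithful $\sigma$, an interaction and a number $r>0$, all rational, with the following property. Let $\rho_L$ be the null hypothesis, and let any stationary Gibbs source of the interaction be the alternative.

1. If $M$ does not halt on the blank tape, then for every $L$ some test has $\mu_L,\lambda_L\le e^{-rL^2}$. Hence $B_e(r)\ge r$.
2. If $M$ halts, then for all large $L$ every test has $\mu_L+\lambda_L\ge e^{-rL^2/k}$. Hence $B_e(r)\le r/k$.

Consequently, no algorithm approximates $B_e(r)$, or the Chernoff exponent, within any constant factor.

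**Remark 5.1** By contrast, the pressure of the same interaction is computable to any accuracy, since its finite-volume approximations have an explicit error of order $1/L$. □

**Remark 5.2** The test in case 1 measures each site separately in a fixed basis. The same gap therefore holds for the classical stationary field of the measurement outcomes, which is a general source in the sense of [1]. □

*Proof of Theorem 5.1.* Let $A$ be the sum of $|w\rangle\langle w'|+|w'\rangle\langle w|$ over all rules $w\leftrightarrow w'$, including those of the tree letters, and over all positions. Each term has norm one. Let $\kappa$ bound the total norm of the terms of $A$ that touch a given site. Let $N$ count the sites of value $2$. For an integer $t\ge2$, to be fixed at the end, the interaction is given by
$$K=tN+A.$$
Let $\sigma$ be diagonal. It divides the mass $1-3^{-t}$ equally between $(\leftarrow,0)$ and $(\downarrow,0)$, and the mass $3^{-t}$ equally among the other letters. The estimates below hold on every sufficiently large torus, and so they pass to the limit $\omega$.

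*1) Direct part ($M$ does not halt):*

Accept the null hypothesis if at least half of the sites of $\Lambda_L$ have value $0$. Then $\mu_L\le(2e^{-t/2})^{L^2}$.

Fix $J\subset\Lambda_L$. Let $N_J$ count the sites of $J$ with value $2$. Let $U$ be the span of all configurations reachable from those that have value $0$ throughout $J$. This subspace is invariant under $K$, and $N_J$ vanishes on it by Lemma 5.1.

Let $Z'$ be the partition function of the sites outside $J$, formed from the terms that do not touch $J$. Since $\operatorname{Tr}e^X$ is monotone in $X$,
$$\operatorname{Tr}_Ue^K=\operatorname{Tr}_Ue^{K-tN_J}\le\operatorname{Tr}e^{K-tN_J}\le(qe^\kappa)^{|J|}Z',\qquad\operatorname{Tr}e^K\ge e^{(t-\kappa)|J|}Z'.$$
Thus the probability of value $0$ throughout $J$ is at most $(qe^{2\kappa-t})^{|J|}$. Summing over the sets $J$ of size $\lceil L^2/2\rceil$, we obtain
$$\mu_L,\ \lambda_L\le\big(2\sqrt q\,e^{\kappa-t/2}\big)^{L^2}\le e^{-tL^2/3}, \tag{5.5}$$
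provided that $t\ge6(\kappa+\log(2\sqrt q))$.

*2) Converse part ($M$ halts):*

Define a configuration $x$ on $\Lambda_L$ as follows. The outermost sites are walls. The lowest inner row is $\mathbf 0\circ\cdots\circ$. The remaining $n=(L-2)(L-3)$ sites carry tree letters of value $0$. Their arrows form the tree of Lemma 2.2, and the arrow of its root points down to the $\mathbf 0$. Then $P(x)\ge4^{-L^2}e^{-O(L)}$. Since $\min(a,b)\ge ab$ on $[0,1]^2$, inequality (4.1) gives
$$\mu_L+\lambda_L\ge\tfrac12P(x)\,\langle x|\omega_L|x\rangle. \tag{5.6}$$

Walls never move, and no rule reaches across them. In their presence $K=K_{\rm in}+K_{\rm out}$, where $K_{\rm in}$ consists of the terms inside the walls and $K_{\rm out}$ of the terms that do not touch $\Lambda_L$. On the whole torus, $\operatorname{Tr}e^K\le(qe^{t+\kappa})^{L^2}\operatorname{Tr}_{\rm out}e^{K_{\rm out}}$. Hence
$$\langle x|\omega_L|x\rangle\ge(qe^{t+\kappa})^{-L^2}\langle x|e^{K_{\rm in}}|x\rangle. \tag{5.7}$$

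For large $L$ the whole computation fits in the row. It turns $\mathbf 0$ into $\mathbf 2$ in some number $\ell$ of moves, independent of $L$. Raise the tree sites to $1$, children first. Then run the machine. Then raise the tree sites to $2$, parents first. This leads to a single configuration $y$, in $2n+\ell$ moves and in at least $(n!/65^n)^2$ ways. All entries of $K_{\rm in}$ are nonnegative, so, as in (2.4),
$$\langle y|e^{K_{\rm in}/t}|x\rangle\ge(130t)^{-2n}\big(t(2n+\ell)\big)^{-\ell}. \tag{5.8}$$
Therefore
$$\langle x|e^{K_{\rm in}}|x\rangle\ge\langle y|e^{K_{\rm in}/t}|x\rangle^2\,\langle y|e^{(1-2/t)K_{\rm in}}|y\rangle\ge(130t)^{-4n}e^{(t-2)n-o(L^2)}.$$
Since $n=L^2-O(L)$, it follows from (5.6) and (5.7) that
$$\mu_L+\lambda_L\ge\exp\Big\{-\big(4\log(130t)+\log(4q)+\kappa+2\big)L^2-o(L^2)\Big\}. \tag{5.9}$$

Put $r=t/3$. The coefficient of $L^2$ in (5.9) grows only logarithmically in $t$. From $q$, $\kappa$ and $k$ we can therefore compute a $t$ for which this coefficient is less than $r/k$ and (5.5) holds. The last assertion of the theorem follows from the undecidability of the halting problem. □

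**Example 5.1** Replace the rules (5.1)–(5.4) by the single move $\mathbf 0\leftrightarrow\mathbf 2$, with amplitude $h\in[0,1]$. For $h=0$ the direct part applies. For every $h>0$ the converse part applies, with $\ell=1$ and an extra factor $h$ in (5.8). Thus $B_e(r)$ drops from at least $r$ to at most $r/k$ when an arbitrarily weak one-site field is switched on. Unlike the pressure, the exponent is not continuous in the interaction. □

# 6 Generalization to Prescribed Sets of Sizes

In Sections 2 and 4 the exponents oscillate with the parity of $j$. We now show that the failure of convergence is not merely a matter of periodicity.

**Theorem 6.1** Let $\mathcal S$ be a set of integers that is decidable in time polynomial in the number of binary digits, and let $k\ge2$. There are a faithful memoryless source, a Gibbs source and an $r>0$ such that the following hold for all large $L$.

1. If $L\notin\mathcal S$, some test has $\mu_L,\lambda_L\le e^{-rL^2}$.
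2. If $L\in\mathcal S$, every test has $\mu_L+\lambda_L\ge e^{-rL^2/k}$.

**Remark 6.1** If $\mathcal S$ consists of the integers with an even number of binary digits, then $b_L(r)$ converges along no arithmetic progression, nor along the powers of two. □

*Proof of Theorem 6.1.* Choose a machine $M$ that marks the first square and then runs to the right forever in a state $p_1$. If it is switched to a state $p_2$ on square $i$, it counts $i$ in binary, and it halts if and only if $i+2\in\mathcal S$. For large $i$ the count and the decision take $O(i\log i)$ steps and use no square beyond $i$. Add the rule
$$(p_1,b)\dashv\ \leftrightarrow\ (p_2,b)\dashv. \tag{6.1}$$

Use $\sigma$ and the interaction of Section 5, with two changes. The term $g_v$ of rule (5.1) at position $v$ is replaced by $g_v-g_{v+e_1}$. The term $g'_v$ of rule (6.1) enters as $g'_{v+e_1}-g'_v$. After telescoping, both rules act only at the two ends of a row of $\Lambda_L$. Rule (5.1) has a positive sign at the left end, and rule (6.1) has a positive sign at the right end. Enlarge $\kappa$ to allow for these terms.

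*1) Direct part ($L\notin\mathcal S$):*

A word created by (5.1) at the right end cannot grow, and its only move is back to $\mathbf 0\circ\circ$. A word created at the left end follows a deterministic process, namely $M$ with the switch from $p_1$ to $p_2$ on square $L-2$. This process does not halt. The proof of Lemma 5.1 applies with this process in place of $M$, so no site fires. The derivation of (5.5) did not use the signs of the terms, and it applies to $\gamma_L$.

*2) Converse part ($L\in\mathcal S$):*

Let $x$ have the bottom row $\mathbf 0\circ\cdots\circ$, with the tree on the remaining $n=L(L-1)$ sites and no walls. In the configurations reachable from $x$, the letters $\mathbf 0$ and $\vdash$ occur only in the first column, and no head occurs there. So the terms with a negative sign never act, and $K_L$ has nonnegative entries on the span of these configurations.

Now (5.6)–(5.8) hold with $\gamma_L$ and $K_L$ in place of $\omega_L$ and $K_{\rm in}$, and with $\ell=O(L\log L)$. The last factor in (5.8) is still $e^{-o(L^2)}$, so (5.9) follows. We choose $t$ and $r$ as before. □

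**Remark 6.2** Our interactions are specially designed, and three questions remain open. We do not know whether the large deviation principle holds for almost every interaction, whether it holds for one-site observables in stationary Gibbs sources, or whether it always holds when both the state and the observable are defined on a torus. □
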